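\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hil}{\mathcal H}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ind}{\mathbf 1}
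\newcommand{\eps}{\varepsilon}

\title{Absolute continuity of quantum limits on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be the averaging operator on $\Sph$ defined by two or more
rotations with algebraic entries which freely generate a free group. We
prove that every quantum limit of eigenfunctions of $T$, or of approximate
eigenfunctions, is absolutely continuous, both on the sphere and in phase
space. No subsequence has to be discarded. In particular, the Hecke
eigenfunctions of B\"ocherer, Sarnak and Schulze-Pillot do not scar on any
set of measure zero. We also prove that the orbit equivalence relation of
such a group is hyperfinite on a Borel set if and only if the set is null.
The main step is to show that the spectral measure of an eigenvector of
$T$ in a covariant representation is never amenable. Singular measures, on
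the other hand, are shown to be amenable by an entropy argument based on
the flattening lemma of Bourgain--Gamburd and Benoist--de Saxc\'e.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The quantum unique ergodicity problem asks how the mass of eigenfunctions
is distributed in the high-frequency limit. Let $\sigma$ be the
rotation-invariant probability measure on $\Sph$. A \emph{quantum limit}
of a sequence of unit vectors $\psi_j\in L^2(\sigma)$ is a weak$^*$ limit
point of the measures $|\psi_j|^2\sigma$. For general spherical harmonics
these limits can be very singular. Jakobson and Zelditch~\cite{JZ} showed
that every average of uniform measures on great circles occurs. This is
possible because the eigenspaces of the Laplacian are large. To single out
a basis, one also diagonalizes an operator
\begin{equation}\label{eq:T}
 T\psi(x)=\sum_{s\in S}\psi(s^{-1}x),
\end{equation}
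where $S$ is a finite symmetric set of rotations. These are the operators
whose spectral gap solves the Ruziewicz problem~\cite{LPS,Sarnak}. For the
joint eigenfunctions of the Laplacian and the Hecke operators, B\"ocherer,
Sarnak and Schulze-Pillot~\cite{BSSP} conjectured that $\sigma$ is the
only quantum limit.

Their conjecture would follow from subconvex bounds for triple product
$L$-functions (see~\cite{BSSP}, and~\cite{SG} for a recent account). The
methods which settle the analogous problems on arithmetic hyperbolic
surfaces do not carry over. Lindenstrauss~\cite{Lin} uses the
hyperbolicity of the geodesic flow, and Holowinsky and
Soundararajan~\cite{HS} use Fourier expansions at a cusp. The closest
unconditional result is due to Brooks, Le Masson and
Lindenstrauss~\cite{BLL}. When $S$ is a symmetric free generating set,
they prove that every joint eigenbasis of the Laplacian and $T$
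equidistributes along a subsequence of density one. Brooks and
Le Masson~\cite{BLM} obtained logarithmic improvements of the $L^p$ bounds
for such eigenfunctions. These results leave room for exceptional
subsequences with singular limits.

Our starting point is Slutsky's solution of the Borel Ruziewicz
problem~\cite{Slutsky}. It rests on the \emph{singular displacement gap}:
under a spectral gap, no singular probability measure is almost invariant
in total variation. From this he deduces that invariant finitely additive
probability measures give no mass to null sets. Invariance corresponds to
the top eigenvalue of $T$. In this paper we show that, for algebraic
rotations, null sets carry no mass at \emph{any} eigenvalue, including
those in the bulk of the spectrum, where there is no gap to use.

\subsection{Main results}
Suppose that the unit vectors $\psi_j$ tend weakly to zero, as spherical
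harmonics of growing degree do. A \emph{phase space limit} of $(\psi_j)$
is a probability measure $\nu$ on the unit cotangent bundle $S^*\Sph$ such
that, along some subsequence,
\[
 \langle P\psi_j,\psi_j\rangle\longrightarrow\int p\,d\nu
\]
for every classical pseudodifferential operator $P$ of order zero with
principal symbol $p$.

\begin{mainthm}\label{thm:sphere}
Let $k\ge2$, and let $a_1,\dots,a_k\in\SO(3)$ have algebraic entries and
freely generate a free group. Define $T$ by \eqref{eq:T} with
$S=\{a_1^{\pm1},\dots,a_k^{\pm1}\}$. Let $\psi_j\in L^2(\sigma)$ be unit
vectors and $\lambda_j$ real numbers such that
\[
 \|T\psi_j-\lambda_j\psi_j\|_{L^2}\longrightarrow0 .
\]
Then every quantum limit of $(\psi_j)$ is absolutely continuous with
respect to $\sigma$. If $\psi_j\to0$ weakly, then every phase space limit
is absolutely continuous with respect to Liouville measure.
\end{mainthm}

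The rotations by $\arccos(-3/5)$ about the three coordinate axes satisfy
the hypothesis, and for them $T$ is the Hecke operator at the prime
$5$~\cite{LPS}. So Theorem~\ref{thm:sphere} applies to every sequence of
Hecke eigenfunctions for the Hurwitz quaternions, and it uses just one
Hecke operator. It applies equally to thin groups of rotations, for which
there are no $L$-functions and no further Hecke operators. It is an
analogue for the sphere of Bourgain's theorem that quantum limits on flat
tori are absolutely continuous (see~\cite{Jakobson}).

We do not prove the conjecture of~\cite{BSSP}. What remains of it is to
show that the density is constant. Under the hypotheses of the first
assertion of Theorem~\ref{thm:sphere} the density need not be constant,
since $(\psi_j)$ may be a constant sequence.

The theorem is deduced from a statement about a single eigenvector. Let
$G$ be a compact connected Lie group with simple Lie algebra. We call
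$S=\{a_1^{\pm1},\dots,a_k^{\pm1}\}\subseteq G$, $k\ge2$,
\emph{admissible} if
\begin{enumerate}[label=(\roman*)]
\item $a_1,\dots,a_k$ freely generate a free group $\Gamma$;
\item in some basis of the Lie algebra, the matrices $\Ad(a_i)$ have
algebraic entries;
\item any two noncommuting elements of $\Gamma$ generate a dense subgroup
of $G$.
\end{enumerate}
For $G=\SO(3)$ and $G=\mathrm{SU}(2)$, condition (iii) follows from (i),
because all proper closed subgroups are virtually abelian. Covariant
representations and their spectral measures are recalled in
Section~\ref{subsec:covariant}.

\begin{mainthm}\label{thm:covariant}
Let $S\subseteq G$ be admissible, and let $X$ be a homogeneous space of
$G$ with invariant probability measure $m$. In every covariant
representation $(U,M)$ of $(\Gamma,X)$, the spectral measure of every
eigenvector of $\sum_{s\in S}U_s$ is absolutely continuous with respect
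to $m$.
\end{mainthm}

Combined with a construction from~\cite{Slutsky}, the proof also describes
the Borel structure of the action on null sets. Recall that an equivalence
relation is \emph{hyperfinite} if it is an increasing union of Borel
equivalence relations with finite classes.

\begin{mainthm}\label{thm:hyperfinite}
Let $\Gamma\le\SO(3)$ be generated by rotations as in
Theorem~\ref{thm:sphere}. The orbit equivalence relation of $\Gamma$,
restricted to a Borel set $Y\subseteq\Sph$, is hyperfinite if and only if
$\sigma(Y)=0$.
\end{mainthm}

\subsection{Ideas of the proof}
Call a probability measure on $X$ \emph{amenable} if there are maps from
$X$ to probability measures on $\Gamma$ which are arbitrarily close to
equivariant on average (Definition~\ref{def:amenable}). We show that
singular measures are amenable and that spectral measures of eigenvectors
are not. Since the part of an eigenvector over an invariant null set is
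again an eigenvector, Theorem~\ref{thm:covariant} follows.

For the first statement we strengthen the singular displacement gap. Among
the elements of $\Gamma$ of length at most $n$, only subexponentially many
can leave a subexponential fraction of a singular measure in place
(Proposition~\ref{prop:overlap}). As in~\cite{Slutsky}, one tests a
spectral estimate on square roots of smoothed densities. The estimate is
obtained by following the constants in the method of Bourgain and
Gamburd~\cite{BG} and Benoist and de Saxc\'e~\cite{BdS}. It is close in
spirit to the restricted spectral gap of Boutonnet, Ioana and Salehi
Golsefidy~\cite{BISG}. We then run a reversible Markov chain along the
orbits, with a singular stationary measure. Because the action is
isometric, the first $n$ steps reveal only $o(n)$ information about the
starting point. This forces their product into the small set just
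described, so the chain has zero entropy. Zero entropy gives amenability
by the argument of Kaimanovich and Vershik~\cite{KV,Kaimanovich}.

For the second statement, amenability lets us copy the eigenvector onto
the Cayley tree of $\Gamma$, where it becomes a square-summable
approximate eigenvector. After an end of the tree is chosen, the adjacency
operator is a multiple of $W+W^*$, where $W$ is the isometry which spreads
the value at a vertex evenly over its children. Approximate eigenvectors
of such an operator lie almost in the range of each power $W^n$. Their
mass is therefore spread evenly over large cones, and cones equidistribute
in $X$. So the spectral measure is $m$, which is not amenable.

\subsection{Organization}
Section~\ref{sec:prelim} fixes the terminology.
Section~\ref{sec:overlap} counts the large overlaps of a singular measure,
and Section~\ref{sec:amenable} deduces that singular measures are
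amenable. Section~\ref{sec:eigen} treats eigenvectors and proves
Theorems~\ref{thm:sphere} and~\ref{thm:covariant}.
Section~\ref{sec:borel} proves Theorem~\ref{thm:hyperfinite}.
Appendix~\ref{sec:cones} contains the equidistribution of cones.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Throughout, $G$, $S$, $\Gamma$, $X$ and $m$ are as in
Theorem~\ref{thm:covariant}. Put $d=\dim G$ and $q=|S|-1\ge3$, and let
$\Gamma_n$ be the set of elements of word length at most $n$. We give $G$
a bi-invariant Riemannian metric and $X$ the quotient metric, so that $G$
acts on $X$ by isometries. The closed $\rho$-neighbourhood of a set $Z$ is
$Z^{(\rho)}$. A measure on $X$ is \emph{singular} if it is singular with
respect to $m$.

For a measure $\mu$ and a unitary representation $\pi$ we write
$\pi(\mu)=\int\pi(g)\,d\mu(g)$. When $\mu$ lives on $\Gamma$, its norm in
the regular representation on $\ell^2(\Gamma)$ is $\|\mu\|_\reg$. Summing
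Haagerup's inequality~\cite[Lemma~1.4]{Haagerup} over spheres gives
\begin{equation}\label{eq:haagerup}
 \|\mu\|_\reg\le(n+1)^{3/2}\|\mu\|_{\ell^2}
 \qquad\text{if $\mu$ is supported on }\Gamma_n .
\end{equation}

We write $H$ for Shannon entropy, $I$ for mutual information, and
$D(\alpha\|\beta)$ for relative entropy, with natural logarithms. We use
their standard properties, including Pinsker's inequality
$\|\alpha-\beta\|_1^2\le2D(\alpha\|\beta)$.

\subsection{Covariant representations}\label{subsec:covariant}
\begin{definition}[Covariant representations]
A \emph{covariant representation} of $(\Gamma,X)$ on a Hilbert space
$\Hil$ consists of a unitary representation $U$ of $\Gamma$ and a unital
$*$-representation $M$ of the algebra $C(X)$ of continuous complex
functions, such that
\begin{equation}\label{eq:covariance}
 U_gM(f)U_g^{-1}=M(f\circ g^{-1})\qquad(g\in\Gamma,\ f\in C(X)).
\end{equation}
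The \emph{spectral measure} of $v\in\Hil$ is the measure $\nu_v$ on $X$
with $\int f\,d\nu_v=\langle M(f)v,v\rangle$.
\end{definition}

The basic example is $L^2(m)$ with $M$ acting by multiplication, where
$\nu_\psi=|\psi|^2m$. By the spectral theorem, $M$ always extends to
bounded Borel functions, and both \eqref{eq:covariance} and the formula
for $\nu_v$ remain valid for them.

\subsection{Amenable measures}
The group $\Gamma$ acts on the set $\Prob(\Gamma)\subseteq\ell^1(\Gamma)$
of probability measures by $(s\alpha)(g)=\alpha(s^{-1}g)$.

\begin{definition}[Reiter maps and amenability]\label{def:amenable}
The \emph{defect} of a map $\xi\colon X\to\Prob(\Gamma)$ is the function
\[
 \partial\xi(x)=\sum_{s\in S}\|\xi(sx)-s\xi(x)\|_1 .
\]
A \emph{Reiter map} is a continuous map $X\to\Prob(\Gamma_N)$, for some
$N$. A Borel probability measure $\nu$ on $X$ is \emph{amenable} if
$\inf_\xi\int\partial\xi\,d\nu=0$, where $\xi$ ranges over Reiter maps.
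\end{definition}

Quasi-invariance of $\nu$ is not required. The measure $m$ is not
amenable. Indeed, by invariance of $m$, the average
$\bar\xi=\int\xi\,dm$ satisfies
$\sum_s\|\bar\xi-s\bar\xi\|_1\le\int\partial\xi\,dm$, and the left side is
bounded below because $\Gamma$ is a nonamenable group.

\section{Overlaps of singular measures}\label{sec:overlap}

In this section we show that few elements of $\Gamma$ leave a significant
part of a singular measure in place. This is the only place where
algebraicity is used.

\subsection{Escape from subgroups}
\begin{lemma}\label{lem:escape}
There is $A>0$ such that
\[
 |\Gamma_n\cap xJ^{(\rho)}|\le4n+1
\]
whenever $n\ge1$, $\rho\le e^{-An}$, $x\in G$, and $J$ is a proper closed
connected subgroup of $G$.
\end{lemma}

\begin{proof}
Given $d^2$ positive words $w_i$ in two letters, each of length less than
$d^2$, let $\Delta(a,b)$ be the determinant of the $d^2$ matrices
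$\Ad w_i(a,b)$, viewed as vectors in $\R^{d^2}$. This gives a finite list
of polynomials $\Delta$ with integer coefficients in the entries of
$\Ad a$ and $\Ad b$. They all vanish on $J\times J$, since $\Ad J$
preserves a nonzero proper subspace: the Lie algebra of $J$, or any line
if $J$ is trivial. Being Lipschitz on $G\times G$, they satisfy
\begin{equation}\label{eq:Delta-small}
 |\Delta(a,b)|\le C_1\rho\qquad(a,b\in J^{(2\rho)}),
\end{equation}
with $C_1$ independent of $J$.

Suppose that $a,b\in\Gamma_{2n}$ do not commute. They generate a dense
subgroup, which acts irreducibly on the complexified Lie algebra. By
Burnside's theorem, $\Ad a$ and $\Ad b$ generate the algebra $M_d(\C)$.
The span of the positive words of length at most $i$ grows strictly with
$i$ until it is the whole algebra, so $\Delta(a,b)\ne0$ for some $\Delta$
in the list. This number lies in a fixed number field. It has a
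denominator of size $e^{O(n)}$, and all its conjugates have size
$e^{O(n)}$. Since the norm of a nonzero algebraic integer has absolute
value at least one, $|\Delta(a,b)|\ge e^{-C_2n}$, with $C_2$ depending
only on $S$.

Comparison with \eqref{eq:Delta-small} shows that, if $A$ is large and
$\rho\le e^{-An}$, the elements of $\Gamma_{2n}\cap J^{(2\rho)}$ commute
pairwise. They therefore lie in a cyclic subgroup of the free group
$\Gamma$, which meets $\Gamma_{2n}$ in at most $4n+1$ points. Finally, if
$g,g'\in\Gamma_n\cap xJ^{(\rho)}$, then
$g^{-1}g'\in\Gamma_{2n}\cap J^{(2\rho)}$ by bi-invariance of the metric.
\end{proof}

\subsection{A spectral estimate at high frequencies}
Let $\chi_\delta$ be the indicator function of the ball of radius $\delta$
about $1\in G$, normalized to have Haar integral one. We use the following
result of Benoist and de Saxc\'e~\cite[Lemma~2.5]{BdS}, which for
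$\mathrm{SU}(2)$ goes back to~\cite{BG}.

\begin{theorem}[Flattening]\label{thm:flattening}
For all $\alpha,\kappa>0$ there is $\eps>0$ such that the following holds
for all sufficiently small $\delta>0$. Let $\eta$ be a symmetric Borel
probability measure on $G$ with
$\|\eta*\chi_\delta\|_2^2\ge\delta^{-\alpha}$, and suppose that
\[
 (\eta*\eta)(J^{(\rho)})\le\delta^{-\eps}\rho^\kappa
\]
for all $\rho\ge\delta$ and all proper closed connected subgroups $J$.
Then
\[
 \|(\eta*\chi_\delta)*(\eta*\chi_\delta)\|_2
 \le\delta^\eps\|\eta*\chi_\delta\|_2 .
\]
\end{theorem}

The next proof follows~\cite[Section~2]{BdS}. What matters for us is that
$c'$ depends on neither $n$ nor $\mu$. The finite exceptional set may
depend on both.

\begin{proposition}\label{prop:gap}
For every $c>0$ there is $c'>0$ with the following property. If $n\ge1$
and $\mu$ is a probability measure on $\Gamma_n$ with
$\|\mu\|_\reg\le e^{-cn}$, then
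\[
 \|\pi(\mu)\|\le e^{-c'n}
\]
for all but finitely many irreducible unitary representations $\pi$ of $G$.
\end{proposition}

\begin{proof}
Let $\eta=\check\mu*\mu$, where $\check\mu(g)=\mu(g^{-1})$. Then
$\eta^{*j}$ is supported on $\Gamma_{2nj}$, and each of its atoms has mass
at most $\|\eta\|_\reg^j\le e^{-2cnj}$. For $0<\rho\le1$ put
\[
 j(\rho)=\Bigl\lfloor\frac{\log(1/\rho)}{2An}\Bigr\rfloor,
 \qquad \kappa=\frac c{2A}.
\]
By Lemma~\ref{lem:escape}, for $j=j(\rho)$ and all $x$ and $J$,
\begin{equation}\label{eq:nonconc}
 \eta^{*j}(xJ^{(\rho)})\le(8nj+1)e^{-2cnj}\le C(c,n)\,\rho^\kappa .
\end{equation}
(For $j=0$ the first inequality is trivial.) The final bound persists for
all $j\ge j(\rho)$, because $\eta^{*j}$ is then an average of left
translates of $\eta^{*j(\rho)}$. Taking $C(c,n)\ge1$, it also holds for
$\rho>1$.

Let $\eps$ be given by Theorem~\ref{thm:flattening} for this $\kappa$ and
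$\alpha=1/2$, and put $r=\lceil2d/\eps\rceil+1$. These numbers do not
depend on $n$ or $\mu$. Let $\delta$ be small in terms of $c$ and $n$, and
put
\[
 \eta_i=\eta^{*2^ij(\delta)},\qquad N_i=\|\eta_i*\chi_\delta\|_2 .
\]
Then $\delta^{-d}\ge N_0\ge N_1\ge\dots\ge1$. By \eqref{eq:nonconc}, every
$\eta_i$ satisfies the subgroup hypothesis of
Theorem~\ref{thm:flattening}, as soon as $C(c,n)\le\delta^{-\eps}$. The
function $\chi_\delta$ is central and
$\chi_\delta\le C\,\chi_\delta*\chi_\delta$, with $C$ depending only on
$G$. Hence $N_i^2\ge\delta^{-1/2}$ implies
\[
 N_{i+1}\le C\,\|(\eta_i*\chi_\delta)*(\eta_i*\chi_\delta)\|_2
 \le C\delta^\eps N_i\le\delta^{\eps/2}N_i .
\]
This cannot happen $r$ times in a row. Therefore
$N_r^2\le\delta^{-1/2}$.

By Weyl's dimension formula, the weights of an irreducible representation
$\pi$ have norm $O(\dim\pi)$. So there is $b>0$, depending only on $G$,
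such that $\|\pi(\chi_\delta)-1\|\le1/2$ for $\delta=b/\dim\pi$. With this
choice, $\delta$ is as small as we please for all but finitely many $\pi$.
Plancherel's formula gives
\[
 \|\pi(\mu)\|^{2^{r+2}j(\delta)}=\|\pi(\eta_r)\|^2
 \le\frac{4N_r^2}{\dim\pi}\le\frac{4\delta^{1/2}}b\le\delta^{1/4}.
\]
Since $1\le j(\delta)\le\log(1/\delta)/(2An)$, the proposition follows
with $c'=2^{-r-3}A$.
\end{proof}

\subsection{Counting large overlaps}
\begin{definition}[Overlap]
The \emph{overlap} of a Borel probability measure $\nu$ on $X$ at
$g\in\Gamma$ is
\[
 \theta_\nu(g)=(\nu\wedge g_*\nu)(X),
\]
where $\wedge$ denotes the largest common minorant of two measures.
\end{definition}

Note that $\theta_\nu(g^{-1})=\theta_\nu(g)$. In these terms, the singular
displacement gap of~\cite{Slutsky} says that
$\min_{s\in S}\theta_\nu(s)$ is bounded away from one for singular $\nu$.

\begin{proposition}\label{prop:overlap}
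For every $c>0$ there are $\eps>0$ and $n_0$ such that every singular
probability measure $\nu$ satisfies
\[
 \bigl|\{g\in\Gamma_n:\theta_\nu(g)\ge e^{-\eps n}\}\bigr|<e^{cn}
 \qquad(n\ge n_0).
\]
\end{proposition}

\begin{proof}
For $\rho>0$ put
\[
 h_\rho(x)=\frac{\nu(B(x,\rho))}{m(B(x,\rho))},\qquad u_\rho=\sqrt{h_\rho}.
\]
The denominator does not depend on $x$. Thus this smoothing preserves
total mass and order, and commutes with $G$. In particular
$\|u_\rho\|_2=1$, and for the representation $U$ of $G$ on $L^2(m)$,
\begin{equation}\label{eq:overlap-lower}
 \langle U_gu_\rho,u_\rho\rangle\ge\int\min(h_\rho,h_\rho\circ g^{-1})\,dm
 \ge\theta_\nu(g).
\end{equation}
If $K$ is a compact null set, then the Cauchy--Schwarz inequality, applied
on $K^{(\rho)}$ and on its complement, gives
\[
 \|u_\rho\|_1\le m(K^{(\rho)})^{1/2}+\nu(X\setminus K)^{1/2}.
\]
Since $\nu$ is singular, $K$ can be chosen to make the last term
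arbitrarily small. So $\|u_\rho\|_1\to0$ as $\rho\to0$, and $u_\rho\to0$
weakly in $L^2(m)$.

Let $c'$ be given by Proposition~\ref{prop:gap} for $c/3$, and put
$\eps=c'/2$. Suppose that the set in the statement has at least $e^{cn}$
elements, and let $\mu$ be the uniform probability measure on it. By
\eqref{eq:haagerup}, $\|\mu\|_\reg\le e^{-cn/3}$ once $n\ge n_0(c)$. The
isotypic components of $L^2(m)$ are finite-dimensional, so $U(\mu)$ has
norm at most $e^{-c'n}$ on an invariant subspace of finite codimension.
Together with \eqref{eq:overlap-lower} and weak convergence, this gives
\[
 e^{-\eps n}\le\limsup_{\rho\to0}\langle U(\mu)u_\rho,u_\rho\rangle
 \le e^{-c'n},
\]
a contradiction.
\end{proof}

\section{Amenability of singular measures}\label{sec:amenable}

\begin{proposition}\label{prop:amenable}
Every singular Borel probability measure $\nu_0$ on $X$ is amenable.
\end{proposition}

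We fix $\nu_0$ for the whole section. We attach a reversible Markov chain
to it, show that the chain has zero entropy, and read off Reiter maps from
its transition probabilities.

\subsection{A reversible chain}
For $s\in S$ put
\[
 \tau_s=\frac{\nu_0+(s^{-1})_*\nu_0}{2|S|},\qquad
 \nu=\sum_{s\in S}\tau_s,\qquad p_s=\frac{d\tau_s}{d\nu}.
\]
Then $\nu$ is a singular probability measure. We choose the $p_s$ Borel
and nonnegative, with $\sum_sp_s=1$ everywhere. Let $x_0$ have law $\nu$.
Given the past, choose $s_{i+1}=s$ with probability $p_s(x_i)$, and put
$x_{i+1}=s_{i+1}x_i$. Thus
\[
 x_n=w_nx_0,\qquad w_n=s_n\cdots s_1,\qquad w_0=1 .
\]
The identity $s_*\tau_s=\tau_{s^{-1}}$ reads
$s_*(p_s\nu)=p_{s^{-1}}\nu$. Applying it $n$ times shows that
$(x_n,s_n^{-1},\dots,s_1^{-1})$ has the same law as $(x_0,s_1,\dots,s_n)$.
In particular every $x_n$ has law $\nu$, and
\begin{equation}\label{eq:reversal}
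 I(x_n;w_n)=I(x_0;w_n).
\end{equation}

\begin{lemma}\label{lem:information}
We have $I(x_0;w_n)=o(n)$.
\end{lemma}

\begin{proof}
Let $h=H(s_1\mid x_0)=-\E\log p_{s_1}(x_0)$ and fix $\beta>0$. There are
strictly positive continuous functions $\tilde p_s$ with
$\sum_s\tilde p_s=1$ and
\[
 -\E\log\tilde p_{s_1}(x_0)\le h+\beta .
\]
To find them, first replace $p_s$ by $(1-t)p_s+t/|S|$ with $t>0$ small,
which costs at most $-\log(1-t)$. Then approximate in $L^1(\nu)$ by
continuous probability vectors with entries at least $t/|S|$, using that
the logarithm is Lipschitz on $[t/|S|,1]$.

Choose $\rho>0$ such that each $\log\tilde p_s$ changes by at most $\beta$
between points at distance at most $\rho$. Let $\hat x$ be a Borel function
of $x_0$ which takes values in a finite set $Z$ and lies within distance
$\rho$ of $x_0$. Since $w_i$ is an isometry, $w_i\hat x$ lies within
distance $\rho$ of $x_i$ for \emph{every} $i$. The point $w_i\hat x$ is
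determined by $\hat x,s_1,\dots,s_i$, so Gibbs' inequality and
stationarity give
\[
 H(s_{i+1}\mid\hat x,s_1,\dots,s_i)
 \le-\E\log\tilde p_{s_{i+1}}(w_i\hat x)
 \le-\E\log\tilde p_{s_{i+1}}(x_i)+\beta\le h+2\beta .
\]
Hence $H(s_1,\dots,s_n)\le\log|Z|+n(h+2\beta)$. By the Markov property,
$H(s_1,\dots,s_n\mid x_0)=nh$. Therefore
\[
 I(x_0;w_n)\le I(x_0;s_1,\dots,s_n)\le\log|Z|+2\beta n .\qedhere
\]
\end{proof}

\subsection{Zero entropy}
The next lemma converts information into overlap.

\begin{lemma}\label{lem:meet}
For probability measures $\alpha,\beta_1,\beta_2$ on $X$,
\[
 -\log(\beta_1\wedge\beta_2)(X)\le D(\alpha\|\beta_1)+D(\alpha\|\beta_2)+1 .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. Let $f_i=d\alpha/d\beta_i$.
Then $\beta_i\ge f_i^{-1}\alpha$, so
$\beta_1\wedge\beta_2\ge\max(f_1,f_2)^{-1}\alpha$. By Jensen's inequality,
the left side is at most $\int(\log^+f_1+\log^+f_2)\,d\alpha$. Finally
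\[
 \int\log^+f_i\,d\alpha=D(\alpha\|\beta_i)+\int f_i\log^-f_i\,d\beta_i
 \le D(\alpha\|\beta_i)+1/e .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:entropy}
We have $H(w_n)=o(n)$.
\end{lemma}

\begin{proof}
If $\PP(w_n=g)>0$, let $\nu^g$ be the law of $x_0$ given $w_n=g$. The law
of $x_n$ given $w_n=g$ is then $g_*\nu^g$. Hence
\[
 I(x_0;w_n)=\sum_g\PP(w_n=g)\,D(\nu^g\|\nu),\qquad
 I(x_n;w_n)=\sum_g\PP(w_n=g)\,D\bigl(\nu^g\|(g^{-1})_*\nu\bigr).
\]
By Lemma~\ref{lem:meet}, \eqref{eq:reversal} and
Lemma~\ref{lem:information},
\[
 \E\bigl[-\log\theta_\nu(w_n)\bigr]\le2I(x_0;w_n)+1=o(n).
\]
Fix $c>0$, let $\eps$ be given by Proposition~\ref{prop:overlap}, and put
$\Sigma_n=\{g\in\Gamma_n:\theta_\nu(g)\ge e^{-\eps n}\}$. By Markov's
inequality, $\PP(w_n\notin\Sigma_n)\to0$. Since $\log|\Gamma_n|=O(n)$,
\[
 H(w_n)\le\log2+\log|\Sigma_n|+\PP(w_n\notin\Sigma_n)\log|\Gamma_n|
 \le cn+o(n).
\]
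As $c$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Construction of Reiter maps}
\begin{proof}[Proof of Proposition~\ref{prop:amenable}]
Let $\xi_n(x)$ be the law of $w_n^{-1}$ for the chain started at $x$, and
put $h_n=H(w_n\mid x_0)$. Then $h_0=0$, and $h_n=o(n)$ by
Lemma~\ref{lem:entropy}. The law of $w_{n+1}^{-1}$ given $x_0$ is
$\xi_{n+1}(x_0)$, while its law given $x_0$ and $s_1$ is
$s_1^{-1}\xi_n(x_1)$. Since $x_1$ has law $\nu$,
\[
 h_{n+1}-h_n=I(s_1;w_{n+1}\mid x_0)
 =\E\,D\bigl(s_1^{-1}\xi_n(x_1)\,\|\,\xi_{n+1}(x_0)\bigr).
\]
Put $\xi=\frac1N\sum_{n<N}\xi_n$. It differs from
$\frac1N\sum_{n<N}\xi_{n+1}$ by at most $2/N$ in $\ell^1$. By Pinsker's
inequality and concavity of the square root,
\[
 \E\|\xi(x_1)-s_1\xi(x_0)\|_1
 \le\frac2N+\frac1N\sum_{n<N}\sqrt{2(h_{n+1}-h_n)}
 \le\frac2N+\sqrt{\frac{2h_N}N},
\]
which tends to zero as $N\to\infty$.

The Borel map $\xi\colon X\to\Prob(\Gamma_N)$ can be approximated in
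$L^1(\nu)$ by continuous maps into the same simplex. Both $x_0$ and $x_1$
have law $\nu$, so the expectation on the left can also be made
arbitrarily small for Reiter maps. Finally, $\tau_s\ge\nu_0/(2|S|)$ gives
\[
 \int\partial\xi\,d\nu_0
 \le2|S|\sum_{s\in S}\int\|\xi(sx)-s\xi(x)\|_1\,d\tau_s(x)
 =2|S|\,\E\|\xi(x_1)-s_1\xi(x_0)\|_1 .\qedhere
\]
\end{proof}

\section{Eigenvectors and the absolute continuity theorem}\label{sec:eigen}

The following theorem is the main step. It uses only that $S$ is a
symmetric free generating set of a dense subgroup, and it holds for every
eigenvalue.

\begin{theorem}[Eigenvectors are not amenable]\label{thm:not-amenable}
Let $(U,M)$ be a covariant representation of $(\Gamma,X)$, and let $v$ be
a unit eigenvector of $\sum_{s\in S}U_s$. Then $\nu_v$ is not amenable.
\end{theorem}

\subsection{Isometries and cones}
The first lemma is a uniform version of the classical fact that the
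adjacency operator of a half-line has no square-summable eigenvectors.

\begin{lemma}\label{lem:isometry}
Let $W$ be a linear isometry of a Hilbert space into itself, let $t\in\R$,
and let $\Psi_j$ be unit vectors with $\|(W+W^*-t)\Psi_j\|\to0$. Then for
every fixed $n$,
\[
 \|\Psi_j-W^nW^{*n}\Psi_j\|\longrightarrow0\qquad(j\to\infty).
\]
\end{lemma}

\begin{proof}
Let $Q=1-WW^*$, so that $QW=0$. Put $y_{i,j}=QW^{*i}\Psi_j$ for $i\ge0$,
and $y_{-1,j}=0$. Since
$\|y_{i,j}\|^2=\|W^{*i}\Psi_j\|^2-\|W^{*(i+1)}\Psi_j\|^2$,
\begin{equation}\label{eq:wold}
 \sum_{0\le i<n}\|y_{i,j}\|^2=\|\Psi_j-W^nW^{*n}\Psi_j\|^2\le1 .
\end{equation}
Applying $QW^{*i}$ to the hypothesis gives
$y_{i+1,j}-ty_{i,j}+y_{i-1,j}\to0$ for each $i\ge0$. By induction,
$y_{i,j}-u_iy_{0,j}\to0$, where
\[
 u_{-1}=0,\qquad u_0=1,\qquad u_{i+1}=tu_i-u_{i-1}.
\]
The recursion preserves the quantity $u_i^2-tu_iu_{i-1}+u_{i-1}^2=1$. So
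$u_i$ does not tend to zero, and $\sum_iu_i^2=\infty$. By \eqref{eq:wold},
$\limsup_j\|y_{0,j}\|^2\sum_{i<n}u_i^2\le1$ for every $n$, and hence
$y_{0,j}\to0$. Then $y_{i,j}\to0$ for every $i$, and \eqref{eq:wold} gives
the claim.
\end{proof}

\begin{definition}[Cone averages]
For $f\in C(X)$, $s\in S$ and $n\ge1$, put
\[
 C_{n,s}f(x)=q^{-n}\sum f(t_n\cdots t_1x),
\]
where the sum is over the $q^n$ reduced words $t_n\cdots t_1$ in $S$ with
$t_1\ne s$.
\end{definition}

\begin{lemma}\label{lem:cones}
For every $f\in C(X)$ and $s\in S$, the functions $C_{n,s}f$ converge
uniformly to $\int f\,dm$.
\end{lemma}

This is a variant of the equidistribution theorem of Arnold and
Krylov~\cite{AK}. A proof is given in Appendix~\ref{sec:cones}.

\subsection{Transfer to the tree}
\begin{proof}[Proof of Theorem~\ref{thm:not-amenable}]
Let $\sum_sU_sv=\lambda v$, and suppose that $\nu_v$ is amenable. The
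eigenvalue $\lambda$ is real because $S$ is symmetric. On
$\ell^2(\Gamma,\Hil)$ consider the adjacency operator of the Cayley tree
and, for $f\in C(X)$, a diagonal operator:
\[
 (\widetilde T\Psi)(g)=\sum_{s\in S}\Psi(s^{-1}g),\qquad
 (\widetilde M(f)\Psi)(g)=M(f\circ g)\Psi(g).
\]
Given a Reiter map $\xi$, put $r_g(x)=\sqrt{\xi(x)(g)}$ and
\[
 \Psi(g)=U_g^{-1}M(r_g)v .
\]
Since $\sum_gr_g^2=1$, the covariance relation gives
\begin{equation}\label{eq:same-measure}
 \langle\widetilde M(f)\Psi,\Psi\rangle
 =\sum_g\int fr_g^2\,d\nu_v=\int f\,d\nu_v .
\end{equation}
In particular $\|\Psi\|=1$. Using the eigenvalue equation and
$M(r_g)U_s=U_sM(r_g\circ s)$, we obtain
\[
 (\widetilde T\Psi-\lambda\Psi)(g)
 =U_g^{-1}\sum_{s\in S}U_sM\bigl(r_{s^{-1}g}-r_g\circ s\bigr)v .
\]
As $(\sqrt a-\sqrt b)^2\le|a-b|$ for $a,b\ge0$, it follows that
\[
 \|\widetilde T\Psi-\lambda\Psi\|
 \le\sum_{s\in S}\Bigl(\int\|s\xi(x)-\xi(sx)\|_1\,d\nu_v(x)\Bigr)^{1/2}.
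\]
By amenability there are therefore unit vectors $\Psi_j$ which satisfy
\eqref{eq:same-measure} and $\|\widetilde T\Psi_j-\lambda\Psi_j\|\to0$.

Fix an end of the tree whose edges join $g$ to $sg$, $s\in S$. Let
$\mathfrak p(g)$ be the neighbour of $g$ in the direction of this end.
Every vertex has exactly $q$ preimages under $\mathfrak p$, so
\[
 (W\Phi)(g)=q^{-1/2}\,\Phi(\mathfrak p(g))
\]
defines an isometry of $\ell^2(\Gamma,\Hil)$. Its adjoint is $q^{-1/2}$
times the sum over these preimages, and so
\[
 \widetilde T=\sqrt q\,(W+W^*).
\]
Write $\mathfrak p(g)=s(g)g$ with $s(g)\in S$. The preimages of $g$ under
$\mathfrak p^n$ are the elements $t_n\cdots t_1g$, where the word
$t_n\cdots t_1$ is reduced and $t_1\ne s(g)$. Hence
\begin{equation}\label{eq:compress}
 \langle\widetilde M(f)W^n\Phi,W^n\Phi\rangle
 =\sum_g\bigl\langle M\bigl((C_{n,s(g)}f)\circ g\bigr)\Phi(g),\Phi(g)\bigr\rangle .
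\end{equation}

Fix $n$. By Lemma~\ref{lem:isometry}, $\|\Psi_j-W^n\Phi_j\|\to0$ for
$\Phi_j=W^{*n}\Psi_j$, and $\|\Phi_j\|\le1$. So
\eqref{eq:same-measure} and \eqref{eq:compress} give
\[
 \Bigl|\int f\,d\nu_v\Bigr|\le\max_{s\in S}\|C_{n,s}f\|_\infty .
\]
If $\int f\,dm=0$, the right side tends to zero as $n\to\infty$ by
Lemma~\ref{lem:cones}. Thus $\nu_v=m$. This is a contradiction, since $m$
is not amenable.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:covariant}]
Let $v$ be an eigenvector and $N$ a null Borel set. The set $Y=\Gamma N$
is invariant and null, so the projection $M(\ind_Y)$ commutes with every
$U_s$. If $v'=M(\ind_Y)v$ were nonzero, then $v'/\|v'\|$ would be a unit
eigenvector with spectral measure supported on $Y$. That measure would be
amenable by Proposition~\ref{prop:amenable}, contrary to
Theorem~\ref{thm:not-amenable}. Hence $\nu_v(N)\le\nu_v(Y)=\|v'\|^2=0$.
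\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
The set $S$ is admissible. After passing to a subsequence we may assume
that the limit $\nu$ in question is attained along the whole sequence, and
that the bounded sequence $\lambda_j$ converges to some $\lambda$.

Let $\Hil$ be the Hilbert space ultrapower of $L^2(\sigma)$ along a
nonprincipal ultrafilter. Bounded operators on $L^2(\sigma)$ act on it
coordinatewise. Rotations and multiplication operators thus give a
covariant representation of $(\Gamma,\Sph)$. The vector $v=(\psi_j)$
satisfies $Tv=\lambda v$, and its spectral measure is the quantum limit
$\nu$. Theorem~\ref{thm:covariant} gives the first assertion.

For the second, let $\mathcal A$ be the norm closure of the classical
pseudodifferential operators of order zero. By the standard symbol
calculus, the principal symbol identifies the quotient of $\mathcal A$ by
the compact operators with $C(S^*\Sph)$, equivariantly under rotations.
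Let $\Hil_0\subseteq\Hil$ be the closed subspace of sequences which tend
weakly to zero along the ultrafilter. It is invariant under all bounded
operators on $L^2(\sigma)$, and compact operators vanish on it. So
$\Hil_0$ carries a covariant representation of $(\Gamma,S^*\Sph)$. It
contains the eigenvector $v$, whose spectral measure is now the phase
space limit. The group $\SO(3)$ acts transitively on $S^*\Sph$ and
preserves Liouville measure, so Theorem~\ref{thm:covariant} applies again.
\end{proof}

By compactness, the theorem yields an estimate which is uniform over the
whole spectrum.

\begin{corollary}\label{cor:uniform}
Let $T$ be as in Theorem~\ref{thm:sphere}. For every compact null set
$K\subseteq\Sph$ and every $\eps>0$ there are $\rho,C>0$ such that
\[
 \|\psi\|_{L^2(K^{(\rho)})}\le\eps\|\psi\|_{L^2}+C\|T\psi-\lambda\psi\|_{L^2}
 \qquad(\psi\in L^2(\sigma),\ \lambda\in\R).
\]
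\end{corollary}

\begin{proof}
Otherwise the inequality fails with $\rho=1/j$ and $C=j$ for some unit
vectors $\psi_j$ and reals $\lambda_j$. Then
$\|T\psi_j-\lambda_j\psi_j\|\le1/j$. Any quantum limit gives mass at least
$\eps^2$ to every closed neighbourhood of $K$, and hence to $K$. This
contradicts Theorem~\ref{thm:sphere}.
\end{proof}

\section{Hyperfiniteness on null sets}\label{sec:borel}

To prove Theorem~\ref{thm:hyperfinite} we pass from a small defect on
average to a small defect at every point of a null set. For compact sets
this is the usual separation argument relating measurable and topological
amenability (compare~\cite{ADR}). For Borel sets we use Slutsky's
selection by a random threshold~\cite[Section~4]{Slutsky}, with Reiter
maps in place of his fields.

\begin{lemma}\label{lem:compact}
For every compact null set $K\subseteq X$ and every $\eps>0$ there is a
Reiter map $\xi$ with $\partial\xi<\eps$ on $K$.
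\end{lemma}

\begin{proof}
We may assume $K\ne\varnothing$. Let $\mathcal V$ be the set of real
continuous functions on $K$ which dominate $\partial\xi|_K$ for some
Reiter map $\xi$. It is convex, because the defect is convex in $\xi$. If
the lemma fails, $\mathcal V$ misses the open convex set
$\mathcal O=\{u:u<\eps\text{ on }K\}$. By the Hahn--Banach theorem there
is a nonzero continuous functional $\ell$ with
$\sup_{\mathcal O}\ell\le\inf_{\mathcal V}\ell$. It is positive, since
$\mathcal O$ is stable under subtracting nonnegative functions. After
scaling, it is integration against a probability measure $\nu$ on $K$,
and $\sup_{\mathcal O}\ell=\eps$. Thus $\int\partial\xi\,d\nu\ge\eps$ for
all Reiter maps, contrary to Proposition~\ref{prop:amenable}.
\end{proof}

\begin{proposition}\label{prop:uniform}
For every invariant null Borel set $Y\subseteq X$ and every $\eps>0$ there
is a Borel map $\xi\colon Y\to\Prob(\Gamma)$ with $\partial\xi\le2\eps$
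everywhere on $Y$.
\end{proposition}

\begin{proof}
Choose positive integers $L_r$ with $2|S|\sum_{r\ge1}1/L_r\le\eps$.
By~\cite[Lemma~4.2]{Slutsky}, for any positive numbers $\eps_r$ there are
compact sets $K_r$ with $m(K_r)\le\eps_r$ such that each point of $Y$
belongs to infinitely many of them. Take $\eps_r=2^{-r}/|\Gamma_{L_r}|$.
Then $E_r=\Gamma_{L_r}K_r$ is compact and $m(E_r)\le2^{-r}$. Let
$\ell_r(x)\in[0,\infty]$ be the least word length of an element $g$ with
$gx\in K_r$, and put
\[
 \phi_r=\max(0,1-\ell_r/L_r).
\]
This Borel function equals one on $K_r$, vanishes outside $E_r$, and
satisfies $|\phi_r(sx)-\phi_r(x)|\le1/L_r$ for $s\in S$.

Call a nonempty finite set $F$ of indices \emph{good} if some Reiter map
has defect less than $\eps$ on $\bigcap_{r\in F}E_r$, and in that case fix
one such map $\xi^F$. For $x\in Y$ and $\omega\in[0,1)$ consider the
infinite set
\[
 R(x,\omega)=\{r:\phi_r(x)>\omega\}.
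\]
The set $\bigcap_{r\in R(x,\omega)}E_r$ is compact and null, and it
contains $x$. By Lemma~\ref{lem:compact}, some Reiter map has defect less
than $\eps$ on it, and hence on an open neighbourhood of it. By
compactness, some finite initial segment of $R(x,\omega)$ is good. Let
$F(x,\omega)$ be the shortest one. It is a Borel function of $(x,\omega)$
with countably many values. Define
\[
 \xi(x)=\int_0^1\xi^{F(x,\omega)}(x)\,d\omega .
\]
For $s\in S$, the sets $R(x,\omega)$ and $R(sx,\omega)$ agree outside a
set of $\omega$ of measure at most $\sum_r1/L_r$, and then so do
$F(x,\omega)$ and $F(sx,\omega)$. Consequently
\[
 \partial\xi(x)\le\int_0^1\partial\xi^{F(x,\omega)}(x)\,d\omega
 +2|S|\sum_{r\ge1}\frac1{L_r}\le2\eps .\qedhere
\]
\end{proof}

We combine this with a theorem of Naryshkin and
Vaccaro~\cite[Section~5]{NV}.

\begin{theorem}[Naryshkin--Vaccaro]\label{thm:NV}
Let $\mathcal G$ be an acyclic Borel graph of bounded degree. Suppose that
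for every $\eps>0$ there is a Borel assignment of a probability measure
$\alpha_x$ on the component of each vertex $x$, such that
$\|\alpha_x-\alpha_y\|_1\le\eps$ whenever $x$ and $y$ are adjacent. Then
$\mathcal G$ has finite Borel asymptotic dimension, and its connectedness
relation is hyperfinite.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hyperfinite}]
The relation is hyperfinite on $Y$ if and only if it is hyperfinite on
$\Gamma Y$~\cite[Proposition~1.3]{JKL}, so we may assume that $Y$ is
invariant. The points fixed by some nontrivial element of $\Gamma$ form a
countable invariant set. Removing it affects neither condition, so we may
also assume that $\Gamma$ acts freely on $Y$.

If $\sigma(Y)>0$, then the nonamenable group $\Gamma$ acts freely on $Y$
and preserves a probability measure. Such an action is not
hyperfinite~\cite[Proposition~1.7]{JKL}.

If $\sigma(Y)=0$, take $\xi$ from Proposition~\ref{prop:uniform} and put
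$\alpha_x(g^{-1}x)=\xi(x)(g)$. Then
\[
 \|\alpha_{sx}-\alpha_x\|_1=\|\xi(sx)-s\xi(x)\|_1\le2\eps
 \qquad(x\in Y,\ s\in S).
\]
The graph on $Y$ joining $x$ to $sx$ is acyclic of degree $2k$, so
Theorem~\ref{thm:NV} applies.
\end{proof}

\appendix
\section{Equidistribution of cones}\label{sec:cones}

\begin{proof}[Proof of Lemma~\ref{lem:cones}]
The operators $C_{n,s}$ fix constants and do not increase the supremum
norm. By the Peter--Weyl theorem it suffices to treat $f$ in a
finite-dimensional $G$-invariant subspace $V\subseteq C(X)$ orthogonal to
the constants. Give $V$ the $L^2(m)$ norm, and define an operator $B$ on
the orthogonal sum $V^S$ by
\[
 (B\mathbf f)_s=\frac1q\sum_{t\ne s}\mathbf f_{t^{-1}}\circ t .
\]
By induction, $C_{n,s}f$ is the $s$-coordinate of $B^n(f,\dots,f)$. As all
norms on $V$ are equivalent, it is enough to show that $B$ has spectral
radius less than one.

Put $y_t=\mathbf f_{t^{-1}}\circ t$. By convexity,
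\[
 \|B\mathbf f\|^2\le\sum_{s\in S}\frac1q\sum_{t\ne s}\|y_t\|^2=\|\mathbf f\|^2 .
\]
Since $|S|\ge4$, equality forces all $y_t$ to equal one function $u$.
Suppose that $B\mathbf f=\zeta\mathbf f$ with $|\zeta|=1$ and
$\mathbf f\ne0$. Then equality holds, and $\zeta\mathbf f_s=u$ for all
$s$. Hence $u\ne0$ and $u\circ t=\zeta u$ for all $t\in S$. The line $\C u$
is invariant under $\Gamma$, and so under $G$ by density. The group $G$
has no nontrivial characters, so $u$ is constant. This is impossible in
$V$.
\end{proof}

\end{document}
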